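\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[title]{appendix}
\def\Re{\mathop{\rm Re}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\newcommand{\cD}{\mathcal D}\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}\newcommand{\cZ}{\mathcal Z}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Uniform asymptotics of Toeplitz determinants with totally positive
symbols and arbitrary winding number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to an absolute constant factor, the Toeplitz determinant of
every totally positive symbol, for every size and every winding number. The
answer is explicit in terms of one complex number, which solves a gap equation.
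When a single associated quantity $\kappa$ is large, we obtain an asymptotic
formula, including the constant, with a relative error bounded in terms of
$\kappa$ alone. For the Gross--Witten--Wadia model with a logarithmic term of
integer strength $\nu$, this gives the determinant $\det(I_{\nu+i-j}(t))$
uniformly in the size, in $\nu$ and in $t$. The results also cover all
rectangular Schur polynomials at positive arguments, and the lower tail of
geometric last passage percolation with arbitrary row and column parameters.
The proof uses a maximum principle in the zeros and poles of the symbol, in
place of steepest descent analysis.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $f(z)=\sum_k f_kz^k$ be analytic near the unit circle. For $n\ge1$ and
$\nu\in\mathbb Z$ we study the partition function
\begin{equation}\label{D}
D_{n,\nu}(f)=\int_{U(n)}\det f(U)\,(\det U)^{-\nu}\,dU
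=\det\big(f_{\nu+i-j}\big)_{i,j=0}^{n-1}.
\end{equation}
Throughout, the symbol is \emph{totally positive}:
\begin{equation}\label{TP}
f(z)=f_+(z)f_-(1/z),\qquad
f_\pm(z)=e^{\gamma_\pm z}\prod_{i\ge1}\frac{1+\beta_i^\pm z}{1-\alpha_i^\pm z},
\end{equation}
with non-negative summable parameters and $\alpha_i^\pm<1$. By Edrei's theorem
\cite{E}, these are all the symbols with non-negative Toeplitz minors, up to the
normalizations $f\mapsto cz^kf(rz)$.

Three cases have been studied extensively. For $f=e^{\frac t2(z+1/z)}$ the entries
are the Bessel functions $I_{\nu+i-j}(t)$, and \eqref{D} is the
Gross--Witten--Wadia model \cite{GW,W} with the logarithmic term used in
\cite{IOY}. For $f=\prod(1+\beta_iz)$ it is the Schur polynomial
$s_{(n^\nu)}(\beta)$, which counts lozenge tilings of a hexagon with layered
weights. For $f=\prod(1+x_iz)\prod(1+y_j/z)$ and $\nu=0$ it is proportional to
the distribution function of a last passage time \cite{G,BR}.

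For a fixed symbol and a fixed $\nu$, the behavior as $n\to\infty$ is classical;
see \cite{DIK,BW}. Symbols that vary with $n$ have been treated one family and
one regime at a time. In the Bessel case, Baik, Deift and Johansson \cite{BDJ}
analyzed $\nu=0$. Chen, Xu and Zhao treated fixed complex $\nu$, first in the
Painlev\'e II window $t=n+O(n^{1/3})$ \cite{CXZ1} and then on both sides of it,
with the constant terms \cite{CXZ2}. A hexagon with two-periodic layers was solved
in \cite{CDKL}. Byun, Charlier, Moreillon and Simm \cite{BCMS} found the lower
tail of homogeneous geometric last passage percolation up to the constant term.
Limit shapes and fluctuations for parameters in geometric progression are given
in \cite{BJS}. Estimates that hold up to bounded factors across all
degenerations were obtained by Fahs \cite{Fa} in a different setting, that of a
fixed number of Fisher--Hartwig singularities.

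The general problem has two difficulties. The weight $z^{-\nu}f$ is complex, so
potential theory on the circle does not apply. Also, the number of parameters is
unbounded, and so is the variety of critical regimes. We show that one formula
nevertheless covers all cases.

\subsection{Statement of results}

Put $w(z)=z^{-\nu-n}f(z)$. Its zeros and poles lie on the projective real line
cut at $1$. We record them in the distribution $\mu$ of total mass $-2n$ given by
\begin{align*}
\langle\mu,\psi\rangle&=\Lambda_-[\psi]+\Lambda_+[\psi(1/\,\cdot\,)]
-(n+\nu)\psi(0)-(n-\nu)\psi(\infty),\\
\Lambda_\pm[\psi]&=\sum_i\big(\psi(-\beta_i^\pm)-\psi(\alpha_i^\pm)\big)
-\gamma_\pm\psi'(0).
\end{align*}
For $b$ in the upper half-plane $\mathbb H$, let $\theta_b(x)=\arg(b-x)$ for
$x>1$ and $\theta_b(x)=\pi+\arg(b-x)$ for $x<1$. This function is smooth at
$\infty$. The \emph{gap equation} is
\begin{equation}\label{gap}
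\langle\mu,e^{i\theta_b}\rangle=0 .
\end{equation}
It is the usual condition for $b,\bar b$ to be the endpoints of a one-cut
solution. Explicitly, it reads $\Sigma_\pm(b)=n\pm\nu$, where
\[
\Sigma_+(b)=\gamma_+|b|-\gamma_-\Re\frac1b+|b|\sum_i\Big(
\frac{\beta_i^+}{|1+\beta_i^+b|}+\frac{\alpha_i^+}{|1-\alpha_i^+b|}
+\frac1{|b+\beta_i^-|}-\frac1{|b-\alpha_i^-|}\Big),
\]
and $\Sigma_-$ is obtained by exchanging the labels $\pm$ and replacing $b$ by
$1/b$. Define $\kappa=\frac1{16}|\langle\mu,e^{3i\theta_b}\rangle|$ and
\begin{equation}\label{main}
\cD(b)=|w(b)|^n\Big(\frac{\Im b}2\Big)^{n^2}
\exp\Big(-\frac12\Big\langle\mu\otimes\mu,\,
\log\cos\frac{\theta_b(x)-\theta_b(x')}2\Big\rangle\Big).
\end{equation}

\begin{thm}\label{thm1}
There are absolute constants $c,C>0$ such that the following holds for every
symbol \eqref{TP}, every $n\ge1$ and every $\nu\in\mathbb Z$.

{\rm(i)} If $b\in\mathbb H$ solves \eqref{gap}, then $\kappa>0$ and
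\[
c\,(1+\kappa)^{-1/12}\le\frac{D_{n,\nu}(f)}{\cD(b)}
\le\min\big\{1,\;C(1+\kappa)^{-1/12}\big\}.
\]

{\rm(ii)} If \eqref{gap} has no solution in $\mathbb H$ and $D_{n,\nu}(f)\ne0$,
then
\[
e^{-1}\cD_*\le D_{n,\nu}(f)\le\cD_* .
\]
Here $\cD_*$ is the least positive boundary value $\cD(x+i0)$ over the real
points $x\neq0$ at which $f$ is analytic and non-zero.
\end{thm}

There are at most three positive boundary values. The one on the negative axis is
the expression in the strong Szeg\H o theorem.

\begin{thm}\label{thm2}
In case {\rm(i)}, for $\kappa\ge1$,
\[
D_{n,\nu}(f)=e^{\zeta'(-1)}\,\kappa^{-1/12}\,\cD(b)\,
\big(1+O(\kappa^{-1/9})\big),
\]
where $\zeta$ is the Riemann zeta function and the implied constant is absolute.
\end{thm}

\begin{cor}\label{corB}
Let $n\ge1$ and $\nu\ge0$ be integers and let $t>0$, with $t>n$ if $\nu=0$.
Define $\xi\ge0$ and $s\in(0,1)$ by $n=ts\cosh\xi$ and $\nu=t(1-s)\sinh\xi$.
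Then Theorems \ref{thm1}{\rm(i)} and \ref{thm2} hold for
$\det(I_{\nu+i-j}(t))_{i,j=0}^{n-1}$ with
\begin{gather*}
\log\cD=\frac{t^2s}4\big(1+3(1-s)\cosh2\xi\big)-n\nu\xi
+\frac{n^2}2\log s+\frac{\nu^2}2\log(1-s),\\
\kappa=\sqrt{n^2(1-s)^3+\nu^2s^3}\ \ge\ \tfrac12\min(n,\nu).
\end{gather*}
For $\nu=0$ and $t\le n$, the determinant lies between $e^{t^2/4-1}$ and
$e^{t^2/4}$.
\end{cor}

Thus, as $\min(n,\nu)\to\infty$, a single asymptotic formula holds uniformly for
$0<t<\infty$. For fixed $\nu/n>0$ the free energy is analytic in $t/n$, so the
third-order phase transition disappears. The Painlev\'e II window of
\cite{CXZ1} lies in the region of bounded $\kappa$.

\begin{cor}\label{corL}
Let $G$ be the last passage time of a finite rectangle with independent weights,
the weight at $(i,j)$ being $k\geq0$ with probability $(1-x_iy_j)(x_iy_j)^k$,
where $x_i,y_j\in(0,1)$. Let $f=\prod(1+x_iz)\prod(1+y_j/z)$, $\nu=0$ and
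\[
1\le n<\min_{\max y_j<u<1/\max x_i}\Big(\sum_i\frac{x_iu}{1-x_iu}
+\sum_j\frac{y_j}{u-y_j}\Big).
\]
Then \eqref{gap} has a solution, and Theorems \ref{thm1}{\rm(i)} and \ref{thm2}
hold with $\mathbb P(G\le n)\big/\prod_{i,j}(1-x_iy_j)$ in place of $D_{n,0}(f)$.
\end{cor}

For a homogeneous $p\times p$ square and $n=\delta p$ one finds
$\kappa=\frac p2\delta(1+\delta)(2+\delta)\cos^3(\frac12\arg b)$. This reproduces
the logarithmic and constant terms of \cite[Theorem 1.1]{BCMS}.

\begin{rem}
Unlike \cite{CXZ1,CXZ2}, we treat only integer $\nu$. The constant $c$ comes from
a compactness argument and is not explicit. The exponent $1/9$ is not expected to
be optimal; the genus expansion suggests $2$.
\end{rem}

\begin{rem}
The differential equations below are the BPZ equations at central charge one, and
the products \eqref{UW} denoted $U_\varsigma$ are known solutions; see \cite{PW}.
Our comparison function $W$ is the free-field correlation with a twist field
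inserted \cite{Z}. Such insertions at the endpoints of a cut are familiar in the
physics of matrix models \cite{K}. A maximum principle for BPZ equations was used
in \cite{FK} to prove uniqueness. Here it is used quantitatively, with barriers
that do not depend on the number of points.
\end{rem}

Section \ref{s2} rewrites the ratio $D_{n,\nu}/\cD$ as a function of angles and
derives its differential equations. Section \ref{s3} supplies the boundary
estimates. The maximum principle is set up in Section \ref{s4}, where it gives
the bounds for bounded $\kappa$, and it is applied to large $\kappa$ in Section
\ref{s5}. The theorems are assembled in Section \ref{s6}. Three elementary
computations are placed in the Appendix. Constants are absolute unless stated
otherwise.

\section{Configurations and the differential identity}\label{s2}

\subsection{Configurations}

A \emph{configuration} is an even number $N>0$ of angles $\theta_j$ in an interval
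of length less than $\pi$, divided into three consecutive groups $A<B<C$. Points
may coincide only within a group. Put $\epsilon_j=1$ on $B$ and $\epsilon_j=-1$
on $A\cup C$. Write $\theta_{jk}=\theta_j-\theta_k$, and for odd $k$ set
\[
v_j=\epsilon_je^{i\theta_j},\qquad t_k=\sum_jv_j^k,\qquad T=|t_3|,\qquad
n_X=\tfrac N2-|X|\quad(X=A,B,C).
\]
The configuration is \emph{closed} if $t_1=0$.

The \emph{height function} $h$ is the integer-valued step function with jump
$\epsilon_j$ at $\theta_j$ and $h(\theta+\pi)=-h(\theta)$. Integrating over a
period of length $\pi$,
\[
t_k=\int e^{ik\theta}dh=-ik\int he^{ik\theta}d\theta .
\]
Shifting the period permutes the groups cyclically. A \emph{junction} is a point
chosen between two adjacent groups. At the junctions before $A$, before $B$ and
before $C$, the heights are $n_B$, $-n_C$ and $n_A$. If all $n_X\ge1$, then $h$ has
three \emph{lobes} of alternating sign per period, each containing a junction. A
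\emph{zero gap} is a maximal open interval on which $h=0$.

Let $f$ be rational and $b\in\mathbb H$. The poles of $w$ in $(1,\infty]$, its
zeros, and its poles in $[0,1)$ form three groups of points $x_j$, where $\infty$
is counted according to $\mu$. The angles $\theta_j=\theta_b(x_j)$ form a
configuration with $n_B=n$ and $T=16\kappa$. It is closed exactly when
\eqref{gap} holds.

Assume that all $n_X\ge0$. With
$[X,Y]=\prod_{j\in X,\,k\in Y}\sin\theta_{jk}$, introduce the Sylvester sum
\begin{equation}\label{R}
\cR=\bigg|\sum_{S\subset A,\ |S|=n_B}
\frac{[S,B]\,[A\setminus S,C]}{[S,A\setminus S]}\bigg|,
\end{equation}
and, for any signs $\varsigma_j=\pm1$, the products
\begin{equation}\label{UW}
U_\varsigma=\prod_{j<k}|\sin\theta_{jk}|^{\varsigma_j\varsigma_k/2},\qquad
W=2^{-N/4}\prod_{j<k}\Big|\frac{v_j-v_k}{v_j+v_k}\Big|^{1/2}.
\end{equation}
Let $\Pi$ be the product over $j<k$ of $|\sin\theta_{jk}|^{1/2}$ for pairs in the
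same group and $|\sin\theta_{jk}|^{-1/2}$ for the other pairs. Put
\[
\cZ=\cR\,\Pi,\qquad \Phi=\cZ/W=\cR/\cR_0 .
\]
Up to a power of $2$, the function $\cR_0=W/\Pi$ is the product of $|v_j-v_k|$
over pairs in different groups, divided by the product of $|v_j+v_k|$ over pairs
in the same group. If the angles are taken in any one period, and $\varsigma_j$
are the jumps of $h$ there, then $\tan\frac x2=\sin x/(2\cos^2\frac x2)$ gives
\begin{equation}\label{WU}
W=2^{-(\sum\varsigma_j)^2/4}\,U_\varsigma
\prod_{j<k}\Big(\cos\frac{\theta_{jk}}2\Big)^{-\varsigma_j\varsigma_k}.
\end{equation}

\begin{lem}\label{lemR}
$\cR$ is symmetric in the three groups. It is a positive trigonometric
polynomial, symmetric within each group. If $p<p'$ are the junctions next to $B$
and $j\in B$, then $\cR$ is a form of degree $n_B$ in $\sin(\theta_j-p)$ and
$\sin(p'-\theta_j)$ with non-negative coefficients. For rational $f$ and every
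$b\in\mathbb H$,
\begin{equation}\label{DPhi}
D_{n,\nu}(f)=\cD(b)\,\Phi .
\end{equation}
\end{lem}

\begin{proof}
Take a real coordinate in which all $x_j$ are finite, and let
$P_X=\prod_{j\in X}(z-x_j)$. Consider
\begin{equation}\label{H}
H=\bigg|\det\Big(\frac1{2\pi i}\oint
\frac{z^{k+l}P_B}{P_AP_C}\,dz\Big)_{k,l=0}^{n_B-1}\bigg| ,
\end{equation}
with a contour separating $A$ from $C$. The integrand is $O(z^{-2})$. Taking
residues at $A$ gives $H=\cR/|[A,C]|$, with $x_j-x_k$ in place of
$\sin\theta_{jk}$. Taking residues at $C$ shows that $\cR$ is symmetric in $A,C$.
The substitution $S\to A\setminus S$ shows that it is symmetric in $B,C$. The sum
in \eqref{R} is a polynomial in the points of $B$ and $C$, and so, by symmetry, in
all points.

We have $|x_j-x_k|=|\sin\theta_{jk}|\,|x_j-b|\,|x_k-b|/\Im b$. In each term of
$H$ the index $j$ occurs with net exponent $n\epsilon_j$, and the total degree is
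$-n^2$. Reversing the rows of \eqref{D} gives the Hankel determinant of $w$, so
\[
D_{n,\nu}(f)=|w(b)|^n(\Im b)^{n^2}H(\theta).
\]
A zero or pole at $\infty$ is included by continuity. Since
$\cZ=H(\theta)U_\epsilon$ and $\sum\epsilon_j=-2n$, \eqref{DPhi} follows from
\eqref{WU}.

Finally, send $p,p'$ and the third junction to $\infty,0,1$. The configuration
then comes from a symbol \eqref{TP} with $n=n_B$ and $\nu=n_A$, in which $A$, $B$
and $C$ supply the $\alpha^+$, $\beta^+$ and $\alpha^-$. The Cauchy--Binet and
Jacobi--Trudi formulas \cite{M} give
\begin{equation}\label{Ges}
D_{n,\nu}(f)=\sum_{\ell(\lambda)\le n}s_{\lambda+(\nu^n)}(f_+)\,s_\lambda(f_-)
\qquad(\nu\ge0),
\end{equation}
where $s_\lambda(f_\pm)$ is the Schur function whose $h_k$ are the Taylor
coefficients of $f_\pm$. This is a polynomial in each $\beta_i^+$, of degree at
most $n$ and with non-negative coefficients. The term $\lambda=\emptyset$ is
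positive because $|A|\ge n$.
\end{proof}

\subsection{Differential identity}

Write $\partial_j=\partial/\partial\theta_j$ and
\[
\cL_j=\partial_j^2+\sum_{k\ne j}
\frac{\epsilon_j\epsilon_k\,\partial_j-\cos\theta_{jk}\,\partial_k}
{\sin\theta_{jk}} .
\]

\begin{pro}\label{proDE}
$\Phi$ is invariant under rotations, and
\begin{gather}
\cL_j\Phi=\tfrac14\Phi,\qquad
\sum_ke^{2i\theta_k}\partial_k\log\Phi=-\tfrac i2\,t_1^2,\label{DE}\\
\cL_jt_1=-t_1,\qquad\cL_jt_3=-3t_3-6v_j^2t_1.\label{Lt}
\end{gather}
\end{pro}

\begin{proof}
By \eqref{R}, $\cZ$ is a signed sum of products $U=U_\varsigma$ with
$\sum\varsigma_k=0$; take $\varsigma=1$ on $S\cup B$. Let $c_k=\cot\theta_{kj}$
and
\[
\mathcal B_j=\partial_j^2+\sum_{k\neq j}\big(c_k\partial_k-\tfrac14(1+c_k^2)\big).
\]
In the next display all sums omit the index $j$, and
$s_k=\epsilon_j\epsilon_k/\sin\theta_{kj}$. The addition formula for the cotangent
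gives
\begin{align*}
\frac{\partial_j^2U}U&=-\tfrac12\sum\varsigma_j\varsigma_k(1+c_k^2)
+\tfrac14\Big(\sum\varsigma_kc_k\Big)^2,\\
\sum c_k\frac{\partial_kU}U&=\tfrac12\sum\varsigma_j\varsigma_kc_k^2
-\tfrac14\sum_{k\ne l}\varsigma_k\varsigma_l(1+c_kc_l),\\
\frac{\partial_j^2W}W&=-\tfrac12\sum s_kc_k+\tfrac14\Big(\sum s_k\Big)^2,\qquad
\sum c_k\frac{\partial_kW}W=\tfrac12\sum s_kc_k-\tfrac14\sum_{k\ne l}s_ks_l .
\end{align*}
Hence $\mathcal B_j\cZ=\frac14\cZ$ and $\mathcal B_jW=0$. Conjugating
$\mathcal B_j$ by $W$ gives $\cL_j$, which proves the first identity.

Next use $(v_k^2-v_l^2)\cot\theta_{kl}=i(v_k^2+v_l^2)$ and
$\epsilon_k\epsilon_l(v_k^2-v_l^2)/\sin\theta_{kl}=2iv_kv_l$. They show that
$\sum_kv_k^2(\partial_k+\frac i2)$ annihilates each $U$ and multiplies $W$ by
$\frac i2t_1^2$. This is the second identity.

With $u=v_k/v_j$, the $k$-th term of $\cL_jt_m$ is
$-mv_j^m(u^{m+2}+u^m-2u)/(u^2-1)$. Taking $m=1,3$ gives \eqref{Lt}.
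\end{proof}

\section{Estimates for closed configurations}\label{s3}

\subsection{Moments and heights}

Let $q(\theta)=\prod_{i=1}^3\sin(\theta-p_i)$, where $p_1,p_2,p_3$ are junctions.
For an integer $M\ge1$, let $\omega_M$ be the measure of $\{|h|<M\}$ in one period.

\begin{lem}\label{lemG}
A closed configuration has $n_A,n_B,n_C\ge1$ and
\begin{equation}\label{mom}
0<\sum_j|q(\theta_j)|\le T/4,\qquad|t_k|\le Ck^4T,\qquad
\pi-\omega_M\le C(T/M)^{1/4}.
\end{equation}
In particular, there is $c_1\in(0,1)$ such that $T\le c_1M$ implies
$\omega_M>\pi/2$.
\end{lem}

\begin{proof}
If some $n_X\le0$, then $h$ has one sign on an interval $(s,s+\pi)$. This
contradicts $\int h\sin(\theta-s)\,d\theta=0$.

The numbers $\epsilon_jq(\theta_j)$ all have the same sign, and $q$ equals
$-\frac14\sin(3\theta-\sum p_i)$ plus a combination of $e^{\pm i\theta}$. This
gives the first inequality.

Let $q_*=\prod\sin(\theta-s_i)$, where $s_1,s_2,s_3$ separate the lobes. Then
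$hq_*$ has one sign, so in the same way $\int|hq_*|\le T/12$. Since
$\int_E|q_*|\ge c|E|^4$ for any subset $E$ of a period, the last inequality
follows.

Finally, divide $z^m$ by $\prod(z-e^{2is_i})$, where $z=e^{2i\theta}$ and
$k=2m-1$. The quotient and the coefficients of the remainder are $O(m^3)$ on the
circle. Multiplying by $he^{-i\theta}$ and integrating gives $|t_k|\le Ck^4T$.
\end{proof}

Thus $\int g\,dh=O(T)$ for every fixed smooth $g$ with $g(\theta+\pi)=-g(\theta)$,
however large $N$ is.

\subsection{Comparison with the Szeg\H o product}

Let $y$ lie in a zero gap, and let $\varsigma_j$ be the jumps of $h$ in
$(y,y+\pi)$. Put $\mathsf P=\cZ/U_\varsigma$. Suppose that $y$ lies between two
points of $B$, and let $p<y<p'$ be the junctions next to $B$. Define
\[
\Delta=\frac{\sin(y-p)\sin(p'-y)}{\sin(p'-p)}
\sum_j\epsilon_j\frac{\cos(\theta_j-y)}{|\sin(\theta_j-y)|}.
\]
For the other groups, define $\Delta$ by cyclic symmetry. We call $y$ a
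\emph{Szeg\H o point} if $\Delta\le0$.

\begin{lem}\label{lemS}
Always $\mathsf P\le1$, and $\mathsf P=1$ if the gap contains a junction. If
$\Delta\le\delta$ with $0\le\delta<1$, then $\mathsf P\ge e^{-1/(1-\delta)}$.
\end{lem}

\begin{proof}
If the gap contains a junction, then some $n_X=0$. By symmetry \eqref{R} may be
taken to have a single term, and that term gives $\cZ=U_\varsigma$.

Otherwise send $p,y,p'$ to $\infty,-1,0$. The weight in \eqref{H} becomes a
multiple of $z^{-n}f_+(z)f_-(1/z)$, with $n=n_B$, $\beta_i^\pm<1$ and
$\alpha_i^+\alpha_j^-<1$. Let $B'$ and $B''$ be the parts of $B$ before and after
$y$. Then
\[
\mathsf P=H\,\bigg|\frac{[A,C]\,[B',B'']}{[A,B'']\,[B',C]}\bigg|
=D_{n,0}(f)\,
\frac{\prod(1-\alpha_i^+\alpha_j^-)\prod(1-\beta_i^+\beta_j^-)}
{\prod(1+\alpha_i^+\beta_j^-)\prod(1+\beta_i^+\alpha_j^-)} .
\]
By \eqref{Ges} and the Cauchy identity, $\mathsf P=F(n)$. Here $F$ is the
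distribution function of $\ell=\ell(\lambda)$ under the probability measure
proportional to $s_\lambda(f_+)s_\lambda(f_-)$. In particular $\mathsf P\le1$.

We next bound $\mathbb E\ell$, following the idea of Rains \cite{Ra}. Put
$g_\pm(u)=1/f_\pm(-u)$. For $u<1$ close to $1$,
\begin{equation}\label{Pieri}
g_+(u)g_-(u)\,\mathbb E\,u^{-2\ell}\le g_+(1/u)g_-(1/u).
\end{equation}
To see this, expand both sides by the Pieri rule, as sums over triples
$(\lambda,\lambda^+,\lambda^-)$ such that $\lambda^\pm/\lambda$ are vertical
strips. For fixed $\lambda^\pm$, each column length of $\lambda$ ranges over an
interval. Reflection in these intervals is an involution
$\lambda\mapsto\tilde\lambda$ with
\[
|\lambda|+|\tilde\lambda|=|\lambda^+|+|\lambda^-|-\max\ell(\lambda^\pm).
\]
It matches each term on the left of \eqref{Pieri} with a term on the right that
is at least as large. Letting $u\uparrow1$ gives
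\[
\mathbb E\ell\le\sum\frac{\alpha}{1+\alpha}+\sum\frac\beta{1-\beta}=n+\Delta,
\]
with sums over all the parameters. The equality holds because $\Delta$ is the
value at $z=-1$ of $z\partial_z\sum_j\varsigma_j\log|z-x_j|$.

The Desnanot--Jacobi identity gives
$D_{m,0}^2-D_{m+1,0}D_{m-1,0}=D_{m,1}D_{m,-1}\ge0$. So the piecewise linear
interpolation $\varphi$ of $\log F$ is concave, non-decreasing and non-positive.
Since $F(\ell)$ dominates a uniform random variable, Jensen's inequality gives
\[
(1-\delta)\varphi(n)\ge\varphi(n+\delta)\ge\varphi(\mathbb E\ell)
\ge\mathbb E\log F(\ell)\ge-1.\qedhere
\]
\end{proof}

\begin{lem}\label{lem0}
Closed configurations with $T\le c_1$ satisfy $\Phi\le e^{CT^2}$. Along any
sequence of closed configurations with $N$ bounded and $T\to0$, we have
$\liminf\Phi\ge e^{-1}$.
\end{lem}

\begin{proof}
Since $\omega_1>\pi/2$, some zero gap has length at least $\pi/6$. We may assume
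that it lies in $B$. Let $y$ be its midpoint. By \eqref{WU},
\[
\log\frac{\mathsf P}\Phi=\log\frac W{U_\varsigma}
=-\frac12\iint_{(y,y+\pi)^2}\log\cos\frac{\theta-\theta'}2\,dh\,dh .
\]
The kernel is smooth near the support of $dh\otimes dh$, so this is $O(T^2)$ by
\eqref{mom}. This proves the first claim. In the same way,
$\Delta=O(T/\sin(p'-p))$.

By Lemma \ref{lemS} it remains to show that $\Delta\to0$. Since $p'-p\geq\pi/6$,
only the case $d=\pi-(p'-p)\to0$ needs an argument. Work in the period
$(y,y+\pi)$. All three junctions lie in $[p',p+\pi]$, and the lobes have measure
$o(1)$ by \eqref{mom}. So the support of $h$ shrinks to $p'$. The middle lobe lies
in $[p',p+\pi]$, and the other two have the opposite sign. Therefore
$\int h\cos(\theta-p')=0$ implies $\int|h|\le3Nd$. Subtracting from $e^{3i\theta}$
the combination of $e^{\pm i\theta}$ that is tangent to it at $p'$, we get
$T\le C\int|h|(\theta-p')^2=o(d)$.
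\end{proof}

\subsection{Compactness}

\begin{lem}\label{lemC}
Fix $N$ and $\varepsilon>0$. The closed configurations with at most $N$ points and
$T\ge\varepsilon$ form a compact set for $L^1$ convergence of $h$, and $\Phi$ is
continuous on this set.
\end{lem}

\begin{proof}
Pass to a subsequence along which the group sizes are fixed and the angles
converge. The limit of $h$ is non-zero and has $t_1=0$. As in Lemma \ref{lemG}, it
cannot have one sign on a period. So all three lobes survive, and the limit is the
height function of a closed configuration. That configuration is obtained by
cancelling colliding points of adjacent groups.

Cancelling a point of $B$ against a coincident point of $A$ or $C$ does not change
$\Phi$. Indeed, $\Phi=2^{n_B^2}H\prod\cos(\theta_{jk}/2)^{\epsilon_j\epsilon_k}$
depends only on the weight in \eqref{H}. By symmetry the same holds for any two
groups. This proves the claim whenever no factor of $\cR_0$ tends to $0$ or
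$\infty$.

Because the lobes survive, a factor can degenerate in only one way. One group, say
$B$, shrinks to a point together with parts $A^\flat\subset A$ and
$C^\flat\subset C$ of its neighbors, and $|B|>|A^\flat|+|C^\flat|$. In this case
$\cR_0/|[A^\flat,C^\flat]|$ has a positive limit.

First keep the remaining points fixed and distinct. Use a coordinate with
$A<B<C$, and take as contour in \eqref{H} a vertical line that has at least
$|A^\flat|$ points of $B$ weakly to its left and $|C^\flat|$ other points of $B$
weakly to its right. On this line, $P_B/(P_{A^\flat}P_{C^\flat})$ is bounded near
the real axis. By dominated convergence, $H$ tends to the determinant of the
cancelled weight. Now $\cR/|[A^\flat,C^\flat]|$ is a polynomial of bounded degree
in the remaining points. Its convergence is therefore locally uniform in those
points, and they need not be kept fixed.
\end{proof}

\section{The maximum principle}\label{s4}

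\subsection{The operators on closed configurations}

For $\eta\in\mathbb C$, let $g_\eta$ be the time-one map of the M\"obius flow
$\dot\theta=-2\Im(\eta e^{2i\theta})$. Along this flow,
\begin{equation}\label{flow}
\dot t_k=k(\bar\eta\,t_{k-2}-\eta\,t_{k+2}).
\end{equation}
Near a closed configuration, the equation $t_1\circ g_\eta=0$ defines a smooth
function $\eta=t_1/t_3+O(|t_1|^2)$, symmetric within each group. We extend any
function $u$ on closed configurations by setting $\hat u=u\circ g_\eta$.

By \eqref{DE}, $\hat\Phi=\Phi\,(1+O(|t_1|^3))$. Hence, at closed configurations,
\begin{equation}\label{LPhi}
\cL_j\hat\Phi=\tfrac14\Phi .
\end{equation}
Rotate so that $t_3=T$, and put $\tau=t_5/T$ and $\upsilon=t_7/T$. Appendix
\ref{A1} shows that
\begin{equation}\label{LT}
\partial_j\hat T=\sigma(v_j),\qquad\cL_j\log\hat T=-3+\rho(v_j)/T^2,
\end{equation}
where
\begin{align*}
\sigma(v)&=-3\Im(v^3-\tau v),\\
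\rho(v)&=\Re\big(39v^6-36\tau v^4+(18\tau^2-15\upsilon)v^2+3\tau\bar v^2-12\big).
\end{align*}
By \eqref{mom}, $\sigma$ and $\rho$ are bounded by an absolute constant. The same
computation gives $\partial_j\eta=O(T^{-1})$ and $\cL_j\eta=O(T^{-2})$.

Fix $M$ and write $\omega=\omega_M$. Call a point \emph{free} if it is the point
of its group nearest to a junction at which $|h|>M$.

\begin{lem}\label{lemM}
Let $\psi_0,\psi_1$ be smooth, and suppose that
$u=\pm\Phi-\psi_0(T)-\omega\psi_1(T)$ has a local maximum among closed
configurations. If $\psi_1\equiv0$, then $\cL_j\hat u\le0$ there for every $j$. If
$\psi_1>0$, the same holds for every free $j$, and moreover
\begin{equation}\label{Lom}
|\partial_j\hat\omega|\le C\omega/T,\qquad
\cL_j\hat\omega\le-\omega+C\omega/T^2 .
\end{equation}
When other points coincide with $\theta_j$, $\cL_j$ is understood as a limit.
\end{lem}

\begin{proof}
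The extension $\hat u$ has a local maximum. Among the points other than
$\theta_j$, keep together those that coincide. The operator $\cL_j$ respects this
restriction. If no point coincides with $\theta_j$, then $\hat u$ and the
coefficients of $\cL_j$ are smooth, and $\cL_j\hat u\le0$.

Suppose instead that $m\geq1$ other points sit at $\theta_K=\theta_j$. By
reflection we may assume that a free $\theta_j$ is the last point of its group. We
work in the half-space $\theta_j\ge\theta_K$, where $\hat u$ is smooth up to the
boundary. The singular part of $\cL_j$ is $\theta_{jK}^{-1}\mathcal N$, where
$\mathcal N=m\partial_j-\partial_K$ points inward. On the boundary, $\mathcal N$
annihilates smooth symmetric functions. For a free point, $\omega$ is linear and
independent of $\theta_j$, and $\partial_K\omega\in\{0,1\}$. A maximum requires
$\mathcal N\hat u=\psi_1\partial_K\omega\le0$, so $\psi_1\partial_K\omega=0$.
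Thus $\mathcal N\hat u$ vanishes on the boundary. At the maximum, the gradient of
$\hat u$ is then zero and its Hessian is non-positive. The singular term tends to
$\mathcal N^2\hat u/(m+1)\le0$, and so $\cL_j\hat u\le0$.

For a free point we have also seen that the arcs forming $\{|h|<M\}$ do not touch
$\theta_j$. The operator $\cL_j$ moves their endpoints with velocity
$\cot(\theta-\theta_j)$, whose derivative is at most $-1$. Since
$\hat\omega=\int_{\{|h|<M\}}g_\eta'\,d\theta$, \eqref{Lom} follows from the bounds
on $\partial_j\eta$ and $\cL_j\eta$.
\end{proof}

\subsection{The upper bound}

\begin{pro}\label{proU}
Every closed configuration satisfies $\Phi\le1$.
\end{pro}

\begin{proof}
Suppose that the supremum over configurations with at most $N$ points exceeds $1$.
By Lemmas \ref{lem0} and \ref{lemC}, it is attained. At the maximum,
$0\ge\cL_j\hat\Phi=\Phi/4$, which is impossible.
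\end{proof}

\subsection{The lower bound for bounded $T$}

The next lemma uses the integrality of $h$ in an essential way.

\begin{lem}\label{lemN}
There is $\varepsilon>0$ with the following properties for closed configurations.

{\rm(a)} If $T\le\varepsilon$, then $\rho(v_j)+\frac18\sigma(v_j)^2\le-17$ for all
$j$.

{\rm(b)} For each $K$ there is $\delta>0$ such that, if $\varepsilon\le T\le K$,
then some $j$ satisfies $|\sigma(v_j)|\ge\delta$ or $\rho(v_j)\le T^2$.
\end{lem}

\begin{proof}
We argue by contradiction along sequences of closed configurations, with no bound
on $N$. Normalize so that $t_3=T$. By \eqref{mom}, after passing to a
subsequence, the junctions converge, $\tau$ and $\upsilon$ converge, and $h/T$
converges to a distribution $\mathfrak h$. We keep the letters $q,\tau,\upsilon$
for the limits. By \eqref{mom}, $q\,\mathfrak h'$ is a measure.

(a) Let $T\to0$. By \eqref{mom}, all points approach the zeros of $q$. Away from
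these zeros $h$ is eventually locally constant, and it vanishes because
$\omega_1\to\pi$. So $\mathfrak h$ is supported at the zeros of $q$. At a zero of
multiplicity $k$, $\mathfrak h'$ has order at most $k$, so $\mathfrak h$ has order
less than $k$. Hence $q\mathfrak h=0$.

It follows that the numbers $a_k=\lim t_k/(kT)$ satisfy
\[
a_{k+6}=e_1a_{k+4}-e_2a_{k+2}+e_3a_k,
\]
where the $e_i$ are the elementary symmetric functions of $z_i=e^{2ip_i}$. From
$a_{\pm1}=0$ and $a_{\pm3}=\pm\frac13$ we obtain
\[
e_3=-1,\qquad\tau=\tfrac53e_1,\qquad\upsilon=\tfrac73(e_1^2+\bar e_1).
\]
Any limit $v$ of points $v_j$ satisfies $v^2=z_1$, say. Then $(z_2v)(z_3v)=-1$, so
$e_1v=v^3+2ir$ with $r\in[-1,1]$. By Appendix \ref{A2}, $|\sigma(v)|\le12$ and
$\rho(v)\le-36$. Hence $\rho+\sigma^2/8\le-18$ in the limit, which proves (a).

(b) Let $T$ converge in $[\varepsilon,K]$, and suppose that
$\max_j|\sigma(v_j)|\to0$ and that $\rho(v_j)>T^2$ for all $j$. Put
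$\mathfrak m=\lim dh$ and
\[
Q(z)=z^3-\tau z^2+\bar\tau z-1,\qquad\text{so that}\qquad
\sigma(v)=\tfrac{3i}2v^{-3}Q(v^2).
\]
The measure $q\mathfrak m$ is carried by the zeros of $Q(e^{2i\theta})$. So $q$
annihilates $Q(e^{2i\theta})\mathfrak m$, and the moments
$t_{k+6}-\tau t_{k+4}+\bar\tau t_{k+2}-t_k$ of the latter satisfy a recurrence of
order three. They vanish for $k=-5,-3,-1$, and therefore for all $k$. Thus
$Q(e^{2i\theta})\mathfrak m=0$ and $\upsilon=\tau^2-\bar\tau$.

Let $v=e^{i\theta}$ correspond to a point of the support of $\mathfrak m$. By
Appendix \ref{A2}, $\rho(v)=3|Q'(v^2)|^2$. Since $\rho(v)\ge T^2$, the zero $v^2$
of $Q$ is simple. So $\mathfrak m$ is a point mass there, and its mass $m$ is an
integer. Testing $\mathfrak m$ against $e^{-i\theta}Q(z)/(z-v^2)$, with
$z=e^{2i\theta}$, gives $T=|m|\,|Q'(v^2)|$. Hence $3T^2/m^2\ge T^2$, and $|m|=1$.

So $\mathfrak m$ consists of one, two or three masses $\pm1$ per period. Their sum
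is even, because $N$ is even. There are therefore exactly two, at points distinct
modulo $\pi$. This contradicts $t_1=0$.
\end{proof}

\begin{pro}\label{proL}
For each $K$ there is $c(K)>0$ such that $\Phi\ge c(K)$ for all closed
configurations with $T\le K/2$.
\end{pro}

\begin{proof}
Let $\chi(T)=T^{-7/8}e^{-\Lambda T}$ and $\psi(T)=\int_T^K\chi$. Then
$\psi\le\chi/\Lambda$ and $\psi(0)<\infty$. By \eqref{LT},
\[
\cL_j\psi(\hat T)=\chi(T)\Big(\Lambda\sigma^2+3T-\frac{\rho+\sigma^2/8}T\Big).
\]
Take $\Lambda=\Lambda(K)$ large. By Lemma \ref{lemN}, at every closed configuration
with $T\le K$ there is a $j$ for which the bracket is at least
$\min(17/\varepsilon,2\varepsilon,1)>1/(4\Lambda)$. For this $j$ we have
$\cL_j\psi>\psi/4$.

Put $u=e^{-2}\psi(T)/\psi(0)-\Phi$, and consider configurations with at most $N$
points and $T\le K$. We have $u<0$ at $T=K$, and also for $T$ near $0$, by Lemma
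\ref{lem0}. If $u$ were positive somewhere, Lemma \ref{lemC} would give a positive
maximum with $0<T<K$. There $0\ge\cL_j\hat u>u/4>0$, which is absurd. So $u\le0$,
and $\psi$ does not depend on $N$.
\end{proof}

\section{Asymptotics for $\Phi$ as $T\to\infty$}\label{s5}

Put $c_0=16^{1/12}e^{\zeta'(-1)}$. We first treat configurations close to that of
a regular hexagon, and then reduce the general case to these.

\subsection{The regular hexagon}

\begin{lem}\label{lemH}
Let $M$ be large. A closed configuration with $\max|h|\le M$ and
$\omega=\omega_M\le M^{-2}$ satisfies
\[
|\Phi-c_0T^{-1/12}|\le C(M^{-2}+M^2\omega)\,T^{-1/12}.
\]
\end{lem}

\begin{proof}
Suppose first that each group consists of $2M$ coincident points, at $0$, $\pi/3$
and $2\pi/3$. This corresponds to $f=(1+z)^{2M}$, $n=\nu=M$ and $b=e^{2\pi i/3}$.
Here $T=6M$ and $\cD=(3^{9/2}2^{-6})^{M^2}$. MacMahon's formula \cite{M} gives
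\[
D_{M,M}=\frac{G(M+1)^3\,G(3M+1)}{G(2M+1)^3},
\]
where $G$ is the Barnes function. Its expansion \cite[\S5.17]{NIST} yields
\[
\Phi=e^{\zeta'(-1)}(3M/8)^{-1/12}\big(1+O(M^{-2})\big),
\]
as required.

In general, $h=\pm M\operatorname{sgn}q_*$ outside a set of measure $\omega$, with
$q_*$ as in Lemma \ref{lemG}. So $t_1=0$ gives
$e^{is_1}-e^{is_2}+e^{is_3}=O(\omega)$. After a rotation, the $s_i$ are within
$O(\omega)$ of $0,\pi/3,2\pi/3$. Hence every lobe reaches height $M$, each group
has $2M$ points, and these lie within $O(\omega)$ of the corresponding $s_i$. In
this region $\partial_j\log\cR_0=O(M)$. Also $\partial_j\log\cR=O(M)$, by the
non-negativity of the coefficients in Lemma \ref{lemR}. Moving the $6M$ points to
the positions above changes $\log\Phi$ by $O(M^2\omega)$ and $\log T$ by
$O(\omega)$.
\end{proof}

\subsection{Barriers and error estimate}

\begin{pro}\label{proA}
Closed configurations with large $T$ satisfy
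\[
\Phi=c_0T^{-1/12}\big(1+O(T^{-1/9})\big).
\]
\end{pro}

\begin{proof}
Fix a large $M$. On the closed configurations with $T\ge c_1M$, consider
\[
u=\pm\big(\Phi-c_0T^{-1/12}\big)-K_1M^{-2}T^{-1/12}+K_2T^{-25/12}
-K_3M^{7/3}\omega T^{-1/3}.
\]
We claim that $u\le0$ for suitable absolute constants $K_1,K_2,K_3$.

By \eqref{LT},
\[
(\cL_j-\tfrac14)\hat T^{-a}=\big(3a-\tfrac14+O(T^{-2})\big)T^{-a}
\qquad\text{for fixed }a.
\]
Wherever \eqref{Lom} holds, we also have
\[
(\cL_j-\tfrac14)(\hat\omega\hat T^{-1/3})
\le\big(-\tfrac14+O(T^{-2})\big)\omega T^{-1/3}\le0 .
\]
If $K_1M^{-2}\le1$, these relations and \eqref{LPhi} give
\begin{equation}\label{sub}
(\cL_j-\tfrac14)\hat u\ge(5K_2-C)\,T^{-25/12}>0,
\end{equation}
once $K_2$ is large. Having fixed $K_2$, choose $K_1$ so that $K_1-K_2/c_1^2$
exceeds the constant of Lemma \ref{lemH}. Then take $K_3$ large, and $M$ large.

We check that $u\le0$ in two boundary cases.
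\begin{itemize}
\item Suppose $T=c_1M$. Then $\omega>\pi/2$, and the last term of $u$ is at most
$-1$. This suffices, because $0<\Phi\le1$.
\item Suppose $\max|h|\le M$, so that $T\le N\le6M$. If $\omega>M^{-2}$, the last
term is again at most $-1$. If $\omega\le M^{-2}$, we apply Lemma \ref{lemH}.
\end{itemize}
Suppose now that $u$ is positive somewhere. By Lemma \ref{lemC}, it has a positive
maximum among the configurations with at most a given number of points. At this
maximum $T>c_1M$ and $\max|h|>M$, so there is a free point $j$. Lemma \ref{lemM}
and \eqref{sub} give $0\ge\cL_j\hat u>u/4>0$. This contradiction proves the claim.

Consequently
\[
|\Phi T^{1/12}-c_0|\le K_1M^{-2}+\pi K_3M^{7/3}T^{-1/4}.
\]
For a given configuration, take $M=\lfloor T^{1/18}\rfloor$.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{s6}

Let $f_m$ be the rational symbol obtained from \eqref{TP} by keeping the first $m$
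parameters of each kind and replacing $e^{\gamma_\pm z}$ by
$(1+\gamma_\pm z/m)^m$. As $m\to\infty$, the determinants converge and the
distributions $\mu$ converge.

\subsection{Solutions of the gap equation}

For rational $f$, Theorems \ref{thm1}(i) and \ref{thm2} follow from \eqref{DPhi}
and Propositions \ref{proU}, \ref{proL} and \ref{proA}.

Let $f$ be general, and let $b$ solve \eqref{gap}. Then $f\not\equiv1$. Take the
junctions at $\theta_b(\infty),\theta_b(0),\theta_b(1)$. Every parameter of $f$
contributes to $\langle\mu,q\circ\theta_b\rangle$ with the same strict sign, so
$\kappa>0$. By \eqref{flow}, $b$ is then a non-degenerate zero of \eqref{gap}.
Hence the gap equation for $f_m$ has solutions $b_m\to b$. Since the constants
are absolute, both statements pass to the limit.

\subsection{The case without a solution}

Let $f$ be rational, with $D=D_{n,\nu}(f)\ne0$. The matrix in \eqref{H} has rank
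at most $\min(|A|,|C|)$, so $n_A,n_C\ge0$. Let $x$ be a real point that is not a
zero or pole of $w$, and write $h(x)$ for the height there. Apply \eqref{WU} to
the period that begins at $x$. As $y\downarrow0$, the angles $\theta_{x+iy}(x_j)$
in this period coalesce, and \eqref{DPhi} gives
\begin{equation}\label{bv}
\cD(x+iy)=(\mathrm{const}+o(1))\,y^{h(x)^2},\qquad
\mathrm{const}=D/\mathsf P\quad\text{if }h(x)=0 .
\end{equation}
So the positive boundary values come from the zero gaps, and by Lemma \ref{lemS}
each is at least $D$. It remains to find a zero gap with $\mathsf P\ge e^{-1}$. If
$n_An_C=0$, there is one with $\mathsf P=1$. Otherwise we use Lemma \ref{lemS} and
the following fact.

\begin{lem}\label{lemD}
If $n_A,n_B,n_C\ge1$ and there is no Szeg\H o point, then \eqref{gap} has a
solution.
\end{lem}

\begin{proof}
Use a coordinate in which $A<B<C$. Up to a unimodular factor, $t_1$ equals
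\[
V(b)=\sum_j\epsilon_j\frac{b-x_j}{|b-x_j|}.
\]
On the real axis $V=2h$. Also $\Im V=\Im b\sum_j\epsilon_j/|b-x_j|$. A point $x$
of a zero gap, in a group of sign $\epsilon$, is a Szeg\H o point exactly when
\begin{equation}\label{Sz}
\epsilon\sum_j\frac{\epsilon_j}{|x-x_j|}\le0 .
\end{equation}
Follow $V$ along a line just above the real axis. Its real part can vanish only
near the three places where $h$ changes sign. There $\Im V$ has the sign of the
group. Near one of the $x_j$ this is because that term dominates, and on a zero
gap it is because \eqref{Sz} fails. These signs are $-,+,-$, while $\Re V$ has the
successive signs $+,-,+,-$. So $\arg V$ changes by $-3\pi$. On a large semicircle
$V\approx-2n_B\,b/|b|$, which adds $\pi$. The winding number is non-zero, so $V$
has a zero in $\mathbb H$.
\end{proof}

Now let $f$ be general, with $D\ne0$ and no solution of \eqref{gap}. The relation
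\eqref{bv} is uniform along the sequence $f_m$, so it persists in the limit. If
$n_A=0$ for infinitely many $m$, then $|C|=n$ is bounded and $f_-$ is rational.
The zero gap at $0$, on which $\mathsf P=1$, then does not shrink, and we are
done. The case $n_C=0$ is the same.

Otherwise Lemma \ref{lemD} provides points $b_m$, each of which is a solution or a
Szeg\H o point for $f_m$. Let $b$ be a limit point. By assumption
$b\notin\mathbb H$. We rule out two further possibilities.
\begin{itemize}
\item The point $b$ is not a zero or pole of $w$ near which $w$ is meromorphic.
If it were, its term would dominate the sum in \eqref{Sz}, with the wrong sign.
\item The point $b$ is not $0$ when $f_-$ is transcendental. In the original
coordinate,
\[
V=(\Sigma_+-n-\nu)\,b/|b|+(\Sigma_--n+\nu).
\]
So near $0$, solutions and Szeg\H o points both satisfy
$\Sigma_-(b_m)\le n-\nu$. But $\Sigma_-(b_m)$, computed for $f_m$, would tend to
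infinity. The point $\infty$ is excluded in the same way.
\end{itemize}
Hence $b$ is a real point at which $w$ is analytic and non-zero. Passing to the
limit gives $h(b)=0$, and $\Delta\le o(1)$ at $b$ for $f_m$. Lemma \ref{lemS} now
gives $\liminf\mathsf P\ge e^{-1}$. This completes the proof of Theorem
\ref{thm1}(ii).

\subsection{Proof of the corollaries}

For Corollary \ref{corB}, put $b=e^{\xi+i\varphi}$ and $s=\sin^2(\varphi/2)$. The
equations $\Sigma_\pm(b)=n\pm\nu$ become $n=ts\cosh\xi$ and $\nu=t(1-s)\sinh\xi$.
For $\nu\geq1$ they reduce to $n/\cosh\xi+\nu/\sinh\xi=t$, which has exactly one
positive root. For $\nu=0$ they are solvable exactly when $t>n$; otherwise Theorem
\ref{thm1}(ii) applies, with $\cD_*=e^{t^2/4}$. The values of $\cD$ and $\kappa$
are computed in Appendix \ref{A3}.

For Corollary \ref{corL}, we use the identity
$\mathbb P(G\le n)=D_{n,0}(f)\prod(1-x_iy_j)$ of \cite{G,BR}. The groups $A$ and
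$C$ are concentrated at $\infty$ and $0$, so the only zero gap is
$(-1/\max x_i,\,-\max y_j)$. By the formula for $n+\Delta$ in the proof of Lemma
\ref{lemS}, the hypothesis says that this gap contains no Szeg\H o point. Lemma
\ref{lemD} applies. \qed

\begin{appendices}
\section{Auxiliary computations}

\subsection{Derivation of \eqref{LT}}\label{A1}

Treat $t_1$ and $\eta$ as quantities of first order. Up to cubic terms,
\eqref{flow} gives
\begin{align*}
t_1\circ g_\eta&=t_1+\bar\eta\bar t_1-\eta t_3-\tfrac12\bar\eta^2\bar t_3
+\tfrac32\eta^2t_5,\\
t_3\circ g_\eta&=t_3+3\bar\eta t_1-3\eta t_5-9|\eta|^2t_3+\tfrac{15}2\eta^2t_7 .
\end{align*}
With $\eta_0=t_1/t_3$, we obtain
$\eta=\eta_0+(\bar t_3\bar\eta_0^2+3t_5\eta_0^2)/(2t_3)$ and
\[
\hat t_3=t_3-3\eta_0t_5-6|\eta_0|^2t_3
-\tfrac32\bar\eta_0^2\frac{\bar t_3t_5}{t_3}
+\eta_0^2\Big(\tfrac{15}2t_7-\tfrac92\frac{t_5^2}{t_3}\Big).
\]
Write $v=v_j$, so that $\partial_jt_k=ikv^k$. By \eqref{Lt}, at $t_1=0$ we have
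$\cL_j(t_1F)=2iv\,\partial_jF$ for smooth symmetric $F$. At $t_3=T$ this gives
$\partial_j\hat t_3=3i(v^3-\tau v)$ and
\[
\cL_j\hat t_3=-3T+T^{-1}\big(30v^6-18\tau v^4+(9\tau^2-15\upsilon)v^2
+3\tau\bar v^2-12\big).
\]
Taking the real part of
$\cL_j\log\hat t_3=\cL_j\hat t_3/T-(\partial_j\hat t_3/T)^2$ gives \eqref{LT}.

\subsection{Two evaluations of $\rho$}\label{A2}

With $Y=v^3$ and $E=\tau v$,
\[
\rho=\Re\big(39Y^2-36EY+18E^2+3E\bar Y-15\upsilon v^2-12\big).
\]

In Lemma \ref{lemN}(a) we have $E=\frac53E_0$, where $E_0=Y+2ir$, and
$\upsilon v^2=\frac73(E_0^2+\bar E_0Y)$. Hence $\sigma=2\Im Y+10r$ and
\[
\rho=\Re\big(39Y^2-60E_0Y+15E_0^2-30E_0\bar Y-12\big)=12(\Im Y)^2-60r^2-48 .
\]

In Lemma \ref{lemN}(b) we have $E=Y-r$ with $r$ real, and
$\upsilon v^2=E^2-\bar EY$. Hence
\[
\rho=\Re\big(39Y^2-36EY+3E^2+18E\bar Y-12\big)=3(2\Re Y+r)^2,
\]
while $|Q'(v^2)|=|3Y-2E+\bar E|=|2\Re Y+r|$.

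\subsection{The Bessel symbol}\label{A3}

Measure $\theta_b$ from $\theta_b(\infty)$. Then $\langle\mu,\psi\circ\theta_b\rangle$
equals
\[
(\nu-n)\psi(0)-(\nu+n)\psi(\varphi)
+\tfrac t2\sin\varphi\,\big(e^\xi\psi'(0)-e^{-\xi}\psi'(\varphi)\big).
\]
Using the gap equation, we find
\[
e^{-3i\varphi/2}\,t_3=16\big(n\cos^3\tfrac\varphi2-i\nu\sin^3\tfrac\varphi2\big),
\]
which gives $\kappa$. The exponent in \eqref{main} equals
\[
\frac{t^2s}4\big(1-(1-s)\cosh2\xi\big)+ts(n\cosh\xi+\nu\sinh\xi)
-\frac{n^2-\nu^2}2\log(1-s).
\]
The logarithm of the prefactor in \eqref{main} is
\[
nt(1-2s)\cosh\xi-n\nu\xi+\frac{n^2}2\log\big(s(1-s)\big).
\]
Adding the two and using the gap equation once more gives the formula for
$\log\cD$.
\end{appendices}

\end{document}
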